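# A Meng–Taubes theorem for real three-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that real monopole Floer homology and real Heegaard Floer homology have the same Euler characteristic, up to sign, for every closed real three-manifold and every real spin$^c$ structure in which the Euler characteristics are defined. For double covers branched over null-homologous knots, these numbers are the coefficients of an explicit Pfaffian whose norm is a twisted Alexander polynomial. This expresses Miyazawa's degree invariant in classical terms for all links of nonzero determinant and all spin$^c$ structures.

## 1. Introduction

A *real three-manifold* is a closed connected oriented $Y$ with an orientation-preserving involution $\tau$ whose fixed set $C$ is a nonempty link. Fix $w\in C$ and a real spin$^c$ structure $\mathfrak s$. A superscript $-$ denotes the $\tau$-anti-invariant part. Call $\mathfrak s$ *even* if
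$$\langle c_1(\mathfrak s)\cup u,[Y]\rangle\equiv0\pmod 4\qquad\text{for all }u\in H^1(Y;\mathbb Z)^- .$$
This is the condition for the real Floer groups based at $w$ to be relatively $\mathbb Z/2$-graded. It is automatic for rational homology spheres.

For even $\mathfrak s$, the signed count of framed real monopoles is an invariant $SW_R(Y,\mathfrak s)\in\mathbb Z/\pm1$. For double branched covers of knots it is Miyazawa's degree, which underlies his exotic embeddings of $\mathbb{RP}^2$ in $S^4$ [Mi]. Li [L2] identified the degree with the Euler characteristic of his group $\widetilde{HMR}$, and asked whether it can be expressed by classical invariants. Guth and Manolescu [GM] defined $\widehat{HFR}$ and predicted that it has the same Euler characteristic. The two groups are conjecturally isomorphic; see [LM].

**Previous results.** The degree has been computed for special families, such as Montesinos knots [KPT], and the two theories have been compared for lens spaces [LM]. The best general results concern links in $S^3$ and the *sum over all spin$^c$ structures*. Srivastava [Sr] expressed this sum for $\widehat{HFR}$ by the Alexander polynomial at $\sqrt{-1}$. Li [L3] recently proved the monopole counterpart, using the gradings of [LM]. The sum determines Miyazawa's degree when the determinant is one.

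We treat each spin$^c$ structure separately, on every real three-manifold.

**Theorem A.** *For every real three-manifold and every even real spin$^c$ structure,*
$$\chi\big(\widetilde{HMR}(Y,\tau,w,\mathfrak s)\big)=\pm SW_R(Y,\mathfrak s)=\pm\chi\big(\widehat{HFR}(Y,\tau,w,\mathfrak s)\big).$$

Now let $Y$ be the double cover of a closed oriented three-manifold branched over a null-homologous knot, with the cover determined by a Seifert surface. Put $H=H_1(Y)/(1+\tau_*)$. Write the elements of $H$ as $e^h\in\mathbb Z[H]$, and set $\overline{e^h}=e^{-h}$.

Let $\Delta_C(t)\in\mathbb Z[H][t^{\pm1}]$ be the twisted Alexander polynomial of $C\subset Y$, that is, $t-1$ times the Reidemeister torsion of its exterior. Here $t$ records intersection with a lift of the Seifert surface. The symbol $\doteq$ means equality up to a factor $\pm e^h$.

**Theorem B.** *In this situation the real spin$^c$ structures are all even and form an $H$-torsor $\{\mathfrak s_h\}$. The Pfaffian $P=\sum_hP_he^h$ of the Fox-calculus matrix (10) below satisfies*
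$$SW_R(Y,\mathfrak s_h)=\pm P_h,\qquad P\,\overline P\doteq\Delta_C(-1).$$

For knots in $S^3$ the signs are explicit. Let $\mathcal T$ be Turaev's torsion function on $\mathrm{Spin}^c(\Sigma_2(K))$. Its values have odd denominators, so $(-1)^{\mathcal T}$ is defined. Normalize the odd integer $\deg(K,\mathfrak s)=\pm SW_R(\Sigma_2(K),\mathfrak s)$ to be $1$ modulo $4$.

**Corollary C.** *Let $K\subset S^3$ be a knot, $H=H_1(\Sigma_2(K))$, and $\mathfrak s_0$ the spin structure. Then*
$$P\doteq\sum_{h\in H}(-1)^{\mathcal T(\mathfrak s_0+2h)}\deg(K,\mathfrak s_0+2h)\,e^h,\qquad P^2\doteq\Delta_C(-1).$$

Setting every $e^h=1$ turns $\Delta_C(-1)$ into $\pm\Delta_K(\sqrt{-1})^2$, which recovers Li's determinant-one formula. Section 7.3 reduces links of nonzero determinant to Theorem B.

These results are real counterparts of the theorems of Meng–Taubes [MT], Turaev [Tu] and Nicolaescu [Ni]. We do not prove that the Floer groups are isomorphic, and we do not compare the absolute signs of [LM] and [Sr].

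**Method.** Both Euler characteristics vary under equivariant Dehn filling as the intersection number of a fixed cycle with a product of lines. In ordinary monopole theory this picture is familiar from [MW]. We show that such a function is determined by its values on any open set of slopes. We also show that every real three-manifold is a filling of a manifold with an open set of equivariant L-space fillings, by an equivariant version of the chainmail construction of [MP, Ag]. On L-spaces both invariants are $\pm1$, and ordinary Turaev torsion matches the signs.

## 2. Definitions and quoted results

### 2.1. The monopole count

Fix an invariant metric and a real spin$^c$ connection $A$, and abbreviate $A+2\pi ib$ to $A+b$. On anti-invariant pairs consisting of a 1-form and a function, put $L(b,f)=(*db+df,\,d^*b)$. The gauge-fixed real monopole equations are
$$L(b,f)=(q(\Psi)+\omega,\,0),\qquad D_{A+b}\Psi=0. \tag{1}$$
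Here $\Psi$ is a real spinor, $q$ is the usual quadratic term, and the anti-invariant coclosed form $\omega$ absorbs the curvature of $A$ and a perturbation. The Dirac equation gives $d^*q(\Psi)=0$, so $f=0$ for solutions.

The group $H^1(Y;\mathbb Z)^-$ acts freely by harmonic gauge transformations equal to $1$ at $w$. On the quotient, (1) is a Fredholm section of index zero with compact zero set. A class $u$ acts on orientations of its determinant line by $(-1)^{\langle c_1\cup u,[Y]\rangle/2}$. For even $\mathfrak s$, the invariant $SW_R$ is the Euler number of this section. Reducibles are included, so it is independent of $\omega$ and the metric.

The first equality of Theorem A is the count in the proof of [L2, Theorem 1.3], which does not need $b_1=0$. After cancelling the high-degree part of the cone of $\upsilon$, each irreducible contributes two generators of equal parity, and each reducible tower contributes $\pm1$. This is the framed count. Our task is the second equality.

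### 2.2. Quoted results

We identify spin$^c$ structures with Turaev's Euler structures. Given a Morse function, these are represented by *Euler chains*: 1-chains whose boundary is the alternating sum of the critical points. The real structures on a given spin$^c$ structure, if any exist, form a torsor over $H^1(Y)^{\tau^*}/(1+\tau^*)H^1(Y)$ [L1]. Floer groups have coefficients in $\mathbb F_2$.

**(Q1)** [GM] Let $(\Sigma,\boldsymbol\alpha,\tau\boldsymbol\alpha,w)$ be a real Heegaard diagram of genus $g\ge3$. Put $X=\mathrm{Sym}^g\Sigma$ and $X_w=\{w\}\times\mathrm{Sym}^{g-1}\Sigma$. The complex for $\widehat{HFR}$ is generated by $\mathbb T_\alpha\cap X^\tau$. The flow lines through a generator and through $w$ determine its real spin$^c$ structure. These structures correspond bijectively to the components of the space of paths from $\mathbb T_\alpha$ to $X^\tau$. The relative grading is
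$$\mathrm{ind}_R-n_w=\tfrac12(\mathrm{ind}-2n_w)-\tfrac14\big(\sigma(\mathbf x)-\sigma(\mathbf y)\big),$$
where $\mathrm{ind}_R$ is the Maslov index of a disc from $\mathbf x$ to $\mathbf y$, the numbers $\mathrm{ind}$ and $n_w$ refer to its double, and $\sigma$ is the triple Maslov index.

**(Q2)** [He] The dimension of $\widehat{HFR}(Y,\mathfrak s)$ is at most that of $\widehat{HF}(Y,\mathfrak s)$.

In (Q3)–(Q5), $Y$ is a rational homology sphere.

**(Q3)** [LiM, KLT] We have $\widetilde H_*(SWF(Y,\mathfrak s))\cong\widehat{HF}(Y,\mathfrak s)$. The real Floer spectrum is the fixed set of an involution on $SWF$, and its Euler characteristic is $\pm SW_R$ [KMT, KPT].

**(Q4)** [Lim, Ni] Let $B$ be a connection for $\mathfrak s$ with $D_B$ invertible, differing from a flat connection by $a$. Let $\mathsf n(B)$ count the ordinary irreducible monopoles for the perturbation whose reducible is $B$. Then
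$$\mathsf n(B)=\pm\mathcal T(\mathfrak s)\pm\tfrac12\eta(D_B)+\kappa\int_Y a\wedge da+c .$$
The signs and $\kappa$ are universal, and $c$ depends only on $Y$ and the metric.

**(Q5)** [Tu] Take a Morse function with one minimum and one maximum. Choose an index-one point, joined to the minimum by flow lines $p_\pm$, and an index-two point, joined to the maximum by $p'_\pm$. Put $k=p_--p_+$ and $k'=p'_--p'_+$. Consider the tuples $\mathbf x'$ of flow lines matching the remaining points of index one and two. The signed number for which $\mathbf x'+p_++p'_+$ represents $\mathfrak s$ is
$$\pm\big(\mathcal T(\mathfrak s)-\mathcal T(\mathfrak s+k)-\mathcal T(\mathfrak s+k')+\mathcal T(\mathfrak s+k+k')\big)+c,$$
with the sign and $c$ independent of $\mathfrak s$. This is the Fourier transform of the formula expressing torsion by a minor of the boundary matrix. The constant comes from the trivial character.

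**(Q6)** [CLM] Stretch a manifold along product necks on which the tangential operators of a path of Dirac operators are invertible. Suppose the endpoint operators are invertible on each piece with cylindrical ends. Then, for long necks, the endpoint operators are uniformly invertible, and the spectral flow is the sum of the spectral flows on the pieces.

**Lemma 1.** *On an L-space, $SW_R=\pm1$ and $\chi(\widehat{HFR})=\pm1$ in every real spin$^c$ structure.*

*Proof.* Both have absolute value at most one, by (Q2), (Q3) and Smith's inequality. The first is odd because there is one reducible and the irreducibles come in pairs. The second is odd because the real generators are the fixed points of an involution on the ordinary generators in $\mathfrak s$, whose number is odd. ∎

## 3. Equivariant L-space fillings

Let $G$ be a graph in the plane $\mathbb R^2\times0\subset S^3$. Its *chainmail link* has a circle $K_v$ bounding a small flat disc $D_v$ at each vertex. For each edge $e$ it has a circle $K_e$ bounding a thin vertical strip along $e$. The two vertical sides of this strip pierce the discs at the ends of $e$.

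**Lemma 2** (compare [Ag]). *Surgery with rational coefficients $a_v\ge1$ on the $K_v$ and $-r_e<0$ on the $K_e$ is an L-space.*

*Proof.* We use the following consequence of the exact triangle [OS2]. If the ends of an interval of slopes have distance one and give L-spaces, and every slope in the interval gives a rational homology sphere, then all these slopes give L-spaces.

Let $\mathsf B$ be the signed incidence matrix. The rational linking matrix is
$$\begin{pmatrix}a&\mathsf B\\ \mathsf B^T&-r\end{pmatrix}.$$
Its Schur complement $-(r+\mathsf B^Ta^{-1}\mathsf B)$ is negative definite, even if $r_e=0$ for one edge that is not a loop. All these surgeries are therefore rational homology spheres. Using the intervals $[m,m+1]$ one vertex at a time, we may assume that the $a_v$ are integers.

Induct on the number of edges. With no edges we have a connected sum of lens spaces. If $e$ is a loop, the top and bottom arcs of $K_e$ can be pulled over and under the rest of the link onto $D_v$. So $K_e$ is a split unknot and contributes a lens space summand.

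Otherwise, $r_e=\infty$ deletes $e$, and $r_e=0$ contracts it. For the contraction, slide one vertex circle over the other along $e$, then cancel the latter against its $0$-framed meridian $K_e$. The two vertex coefficients add. The interval $0\le r_e\le\infty$ now consists of L-space slopes. ∎

**Proposition 3.** *Every real three-manifold is an equivariant Dehn filling of a manifold $M=M_-\cup_\Sigma\tau M_-$ with the following properties.*

1. *$M_-$ is a compression body with outer boundary $\Sigma$, of genus at least three, and inner boundary a union of tori $T_1,\dots,T_n$.*
2. *There is a nonempty open set of slopes on $T_1,\dots,T_n$ whose rational points, together with the mirror slopes on the $\tau T_i$, give L-spaces.*

*Proof.* Let $\tau$ be rotation of $S^3$ by $\pi$ about the $y$-axis. Place vertices $v_1,\dots,v_p$ on this axis, and perform surgery on the $K_{v_i}$ with coefficients in $\{1,2\}$. The involution extends over the surgery tori by $(z,u)\mapsto(\bar z,\bar u)$.

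The sphere $\{x=0\}$ is punctured twice by each circle. Completing it by an invariant annulus in each surgery torus gives a real Heegaard surface. It bounds a handlebody $\mathcal H$, the exterior of the $p$ half-circles in the ball $\{x\le0\}$. Its quotient is a boundary sum of Möbius bands and annuli, according as the coefficients are $1$ or $2$. Thus every compact connected nonorientable surface with nonempty boundary occurs.

The given manifold has a real Heegaard splitting [Na; GM]. Equivariant connected sum with the example $p=1$, coefficient $1$, makes its quotient surface nonorientable. A real surface is determined by its quotient. Hence $Y$ is obtained from one of our models by reparametrizing $\partial\mathcal H$, and doing the mirror operation on $\tau\mathcal H$.

We claim that every reparametrization is realized by surgery on the remaining components of the chainmail link of a graph $G\subset\{x\le0\}$ meeting the axis only in the $v_i$. It suffices to append Dehn twists about the Lickorish generators. Each twist is a surgery on a push-off of the curve into a collar. There are three kinds.

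* *A meridian of the $i$th arc.* This is the circle of a new pendant edge, whose new vertex has coefficient $\infty$.
* *A curve surrounding adjacent feet of arcs $i$ and $i+1$.* This is the circle of a new edge $v_iv_{i+1}$ running near the axis.
* *The boundary of the half-disc $D_{v_i}\cap\mathcal H$.* Its push-off is a flat circle $K'$ with coefficient $\pm1$, enclosing all the piercing points in that half-disc. Slide the arc over $K'$ so that their parallel parts cancel. Then $K'$ is a new vertex carrying the old edges of $v_i$, and it clasps the arc once. Replace the clasp by surgery on an edge circle. The change in the framing of the arc is corrected by twists of the first kind.

This proves the claim. Let $M$ be the exterior of these components and their mirror images. Lemma 2, applied to $G\cup\tau G$, gives property 2.

Finally, drill arcs with ends on $\Sigma$ out of one half of $M$ until it is a compression body. Choose the arcs disjoint from their mirror images, and transfer a neighbourhood of each arc and each mirror arc to the opposite half. This gives property 1. ∎

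## 4. Rigidity of surgery formulas

Fix $(Y,\mathfrak s)$ with $\mathfrak s$ even, and take $M$ from Proposition 3. Identify $T_i$ with $\mathbb R^2/\mathbb Z^2$, and $\mathbb R^2$ with $H^1(T_i;\mathbb R)$ by Poincaré duality. Put
$$W=(\mathbb R^2\setminus\mathbb Z^2)^n,\qquad\Gamma=H^1(M;\mathbb Z)^-,\qquad\Lambda=\Gamma\otimes\mathbb R.$$
Since $M$ has a rational homology sphere filling, restriction embeds $\Lambda$ as a Lagrangian subspace of $\bigoplus H^1(T_i;\mathbb R)=\mathbb R^{2n}$.

A *tuple* is a product $\ell=\ell_1\times\dots\times\ell_n\subset W$ of lines
$$\ell_i=\{x:\langle x,\gamma_i\rangle=j_i\},\qquad\gamma_i\in H_1(T_i)\text{ primitive},\quad j_i\in\mathbb Z+\tfrac12,$$
oriented by the $\gamma_i$. Let $Y(\ell)$ be the filling by solid tori $V_i$ with meridians $\gamma_i$ and by their mirrors. Then $H^1(Y(\ell);\mathbb Z)^-$ is the stabilizer $\Gamma_\ell$ of $\ell$ in $\Gamma$. Write $\Gamma_0=H^1(Y;\mathbb Z)^-$.

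A *relative* spin$^c$ structure is one identified on each boundary torus with the translation-invariant spin structure. On $V_i$ these are classified by the relative Chern number of the meridian disc, which is odd. Exactly one of them, $\mathfrak v(\ell_i)$, has flat connections with boundary values in $\ell_i$. A relative real structure $\mathfrak t$ on $M$ therefore determines a real spin$^c$ structure $\mathfrak s(\ell)$ on each $Y(\ell)$.

Suppose $\ell'$ is obtained from $\ell$ by increasing one $j_i$ by $1$. Then $\mathfrak s(\ell')=\mathfrak s(\ell)+k-\tau k$, where $k$ is the suitably oriented core of $V_i$. If $Y(\ell)$ is a rational homology sphere, put
$$\delta\mathcal T(\ell)=\mathcal T(\mathfrak s(\ell))-\mathcal T(\mathfrak s(\ell)+k)-\mathcal T(\mathfrak s(\ell)-\tau k)+\mathcal T(\mathfrak s(\ell')).$$

A *cycle* will mean a locally finite $\Gamma_0$-invariant $n$-cycle in $W$ supported within bounded distance of $\Lambda$. Let $N\subset W$ be a product of oriented lines and small circles about lattice points, and let $\vec N$ be the sum of the directions of its line factors. If $\vec N\cap\Lambda=0$, the intersection number $z\cdot N$ with a cycle is defined. More generally, if the lines are rational and $\Gamma_N=\Gamma\cap\vec N$ lies in $\Gamma_0$, we define $z\cdot N$ in $W/\Gamma_N$.

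Sections 5 and 6 prove the following.

**Proposition 4.** *There are a relative real structure $\mathfrak t$, a tuple $\ell^0$ with $(Y(\ell^0),\mathfrak s(\ell^0))=(Y,\mathfrak s)$, and cycles $z_{HF},z_{SW}$ with these properties.*

(i) *If $\ell=\ell^0$, or if $Y(\ell)$ is a rational homology sphere, then*
$$z_{HF}\cdot\ell=\pm\chi\big(\widehat{HFR}(Y(\ell),\mathfrak s(\ell))\big),\qquad z_{SW}\cdot\ell=\pm SW_R(Y(\ell),\mathfrak s(\ell)).$$

(ii) *Let $Y(\ell)$ be a rational homology sphere, and let $z$ be either cycle. Then $\frac12(z\cdot\ell'-z\cdot\ell)$ is congruent modulo $2$ to an integer of the form $\pm\delta\mathcal T(\ell)+c$. The sign and $c$ do not depend on $j_1,\dots,j_n$.*

Choose directions $\theta=(\theta_1,\dots,\theta_n)$ in the open set of Proposition 3, with slopes algebraically independent over $\mathbb Q$. Their direct sum is transverse to $\Lambda$. Indeed, transversality is the nonvanishing of a polynomial with rational coefficients, and it holds for the L-space slopes.

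**Lemma 5.** *If a cycle $z$ has zero intersection with every product of lines in $W$ of directions $\theta$, then $z\cdot\ell^0=0$.*

*Proof. Step 1.* Suppose $\vec N\cap\Lambda=0$ and each $N_i$ is a circle, a rational line, or a line of direction $\theta_i$. We show $z\cdot N=0$ by induction on the number of factors not of the last kind.

Write $N=N_1\times N'$, where $N_1$ is such a factor. The space $\Lambda\cap(\mathbb R^2\oplus\vec N')$ projects injectively to $\mathbb R^2$. Its image $\Lambda_1$ is isotropic, so has dimension at most one. It is defined over the field generated by the other slopes, so it does not contain $\theta_1$. It does not contain the direction of $N_1$ either.

Intersecting $z$ with $(\mathbb R^2\setminus\mathbb Z^2)\times N'$ and projecting gives a locally finite 1-cycle $z_1$ within bounded distance of $\Lambda_1$. By induction, $z_1$ has zero intersection with all lines of direction $\theta_1$.

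Since $\theta_1$ is irrational, each lattice point lies between two such lines that enclose no other lattice point of that bounded neighbourhood. Hence $z_1$ has zero intersection with every small circle. Within the neighbourhood, any line not parallel to $\Lambda_1$ is homologous to a line of direction $\pm\theta_1$ plus finitely many small circles. Thus $z_1\cdot N_1=0$.

*Step 2.* Suppose all line factors of $N$ are rational and $\Gamma_N\subset\Gamma_0$. Induct on the number of line factors. If $\Gamma_N=0$, apply Step 1.

Otherwise choose $u\in\Gamma_N$ with, say, $u_1\ne0$. Symplectic pairing with $u$ vanishes on $\Lambda$ and on $\vec N$. It is therefore bounded on the support of $z$, and can be made uniformly large on $N$ by translating $N_1$. So a distant translate of $N$ misses $z$.

The strip between $N_1$ and its translate, with small discs removed, gives a homology whose intersection with $z$ is compact modulo $\Gamma_N$. It expresses $z\cdot N$ as a finite sum of numbers $\pm z\cdot(c\times N')$ with $c$ a small circle. These vanish by induction. ∎

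**Proof of Theorem A.** Take primitive vectors $\gamma_i^{(m)}$ whose directions converge to $\theta_i$ and give L-space fillings. By Lemma 1, both cycles have intersection $\pm1$ with every tuple of these slopes.

Fix $i$, and fix the other lines within distance one of the origin. As in Step 1, the two cycles project to 1-cycles in a strip in the $i$th plane. Its width is bounded, and its angle with $\gamma_i^{(m)}$ is bounded below, uniformly in $m$.

The lattice lines of direction $\gamma_i^{(m)}$ have spacing $1/|\gamma_i^{(m)}|\to0$, while the strip contains boundedly many lattice points per unit length. For large $m$, one such lattice line therefore has no lattice point in the strip. Let $\ell_*,\ell_*'$ be the adjacent tuples on its two sides. Then $z\cdot\ell_*=z\cdot\ell'_*$ for both cycles.

By (ii), every adjacent pair in the $i$th coordinate now satisfies
$$\tfrac12(z\cdot\ell'-z\cdot\ell)\equiv\delta\mathcal T(\ell)-\delta\mathcal T(\ell_*)\pmod2$$
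for both cycles. So the two $\pm1$-valued functions change sign at the same places. Consequently $z_{SW}\cdot\ell=\epsilon_m\,z_{HF}\cdot\ell$ for all tuples of slopes $\gamma^{(m)}$.

Pass to a subsequence with $\epsilon_m=\epsilon$. Intersection numbers with products of lines transverse to $\Lambda$ are locally constant as the lines move in $W$. Thus $z_{SW}-\epsilon z_{HF}$ satisfies the hypothesis of Lemma 5. Its intersection with $\ell^0$ is zero, and (i) proves the theorem. ∎

## 5. The Heegaard cycle

### 5.1. Construction

Build $M_-$ from a ball and collars of the $T_i$. Join each collar to the ball by a 1-handle attached at the origin $o_i\in T_i$, and attach $g-n$ further 1-handles to the ball. Then $\Sigma$ contains disjoint one-holed tori $T_i^\circ$, with interiors identified with $T_i\setminus o_i$, and belt circles $\alpha_{n+1},\dots,\alpha_g$. We may assume that all of these miss $w$. Taking $\alpha_i$ to be the projection of $\ell_i$ for $i\le n$ gives a real diagram for $Y(\ell)$.

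Let $\widetilde X$ be the universal cover of $X$, with deck group $H_1(\Sigma)$. Call a component $\mathcal R$ of the preimage of $X^\tau$ a *sheet*. Its stabilizer is $H_1(\Sigma)^{\tau_*}$. To see this, note that the Abel–Jacobi map takes $X^\tau$ onto the real locus of $\mathrm{Pic}^g(\Sigma)$ with connected fibres, and the components of that locus lift to affine spaces parallel to $H_1(\Sigma;\mathbb R)^{\tau_*}$.

The product
$$Q=T_1^\circ\times\dots\times T_n^\circ\times\alpha_{n+1}\times\dots\times\alpha_g$$
embeds in $X\setminus X_w$. Fix a lift $\widehat Q$. Its interior is $W\times\mathbb R^{g-n}$, and $\widehat{\mathbb T}_\ell=\ell\times\mathbb R^{g-n}$ is a lift of $\mathbb T_\alpha$.

The stabilizer of $\widehat Q$ is Poincaré dual to $H^1(M_-)\subset H^1(\Sigma)$. Since $\tau$ reverses the orientation of $\Sigma$, Mayer–Vietoris identifies the common stabilizer of $\mathcal R$ and $\widehat Q$ with $\Gamma$. It acts on $W$ by the usual translations, and $(\mathcal R\cap\widehat Q)/\Gamma$ is compact.

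On spheres, $c_1(X)$ equals intersection with $X_w$ [OS1]. By doubling, the Maslov index of a disc with boundary on $X^\tau$ has the parity of the number of crossings of its boundary with $X_w$. Every loop in $\mathcal R$ bounds a disc in $\widetilde X$. Hence $\mathcal R$ has an orientation away from $X_w$ that reverses across $X_w$.

By (Q1), the points of $\mathcal R\cap\widehat{\mathbb T}_\ell$ modulo $\Gamma_\ell$ are the generators of one real spin$^c$ structure, and their intersection signs give the relative mod $2$ grading. Choose $\ell^0$ and $\mathcal R$ corresponding to $(Y,\mathfrak s)$. A periodic class $u\in\Gamma_0$ changes the grading by $\pm\frac12\langle c_1(\mathfrak s)\cup u,[Y]\rangle$. Since $\mathfrak s$ is even, $\Gamma_0$ preserves the orientation. Define $z_{HF}$ to be the projection to $W$ of the intersection cycle $\mathcal R\cdot\widehat Q$.

### 5.2. The spin$^c$ labels

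We may assume that $\mathcal R$ meets any specified $\widehat{\mathbb T}_\ell$. Indeed, a generic path from one to the other is a braid, which extends to an isotopy of $\Sigma$. Apply this isotopy to $Q$. It can be supported away from $w$ and from the points of a previously chosen generator, and it changes no intersection number.

Use the Morse function given by our handle decomposition, with a minimum and an index-one point in each $V_i$, and extend it to be odd under $\tau$. The Euler chain of a generator $\mathbf x$ consists of the flow lines through its points and through $w$, together with the flow lines through $o_i,\tau o_i$, which cancel the extra extrema.

Let $\hat{\mathbf x}\in\mathcal R\cap\widehat Q$ lift $\mathbf x$. Cut this chain at $T_i$ and close up both parts with the projection of the segment from $\hat x_i$ to $0$. Do the mirror operation at $\tau T_i$. We obtain a relative real structure $\mathfrak t(\hat{\mathbf x})$ on $M$ and a relative structure on each $V_i$.

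If $j_i=\pm\frac12$, the chain in $V_i$ is one of the two flow lines from the index-one point to the minimum. These differ by the core and are exchanged by a symmetry reversing the meridian disc. So their relative Chern numbers are $\pm1$. Each increment of $j_i$ adds another core, and the Chern number is $\pm2j_i$ with a universal sign. We absorb that sign into the convention for Poincaré duality on $T_i$. The structure on $V_i$ is then $\mathfrak v(\ell_i)$.

The relative spin$^c$ structure underlying $\mathfrak t(\hat{\mathbf x})$ is independent of $\hat{\mathbf x}$. Join two such points by a path $a$ in $\widehat Q$. As in [OS1], the difference of their Euler chains is homologous in $M$ to $\pm(a-\tau a)$. The lift of $\tau$ fixing $\mathcal R$ fixes both ends of $a$. So $a-\tau a$ lifts to a loop in $\widetilde X$ and is zero in $H_1(\Sigma)$.

Take $\mathfrak t=\mathfrak t(\hat{\mathbf x})$ for a generator over $\ell^0$. Real structures are unique on rational homology spheres, so (i) holds for $z_{HF}$.

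### 5.3. Parity

Let $Y(\ell)$ be a rational homology sphere, and suppose $\ell,\ell'$ differ in the first coordinate. Work in the quotient of $\widetilde X$ by the span of the $\alpha$-curves. The sheet $\mathcal R$ embeds in this quotient because $\Gamma_\ell=0$.

Put $\mathbb T'=\alpha_2\times\dots\times\alpha_g$. Let $\Pi$ be $\Sigma$ cut along all the $\alpha_i$, with a small invariant disc about $w$ removed. The map $\Pi\times\mathbb T'\to X\setminus X_w$ lifts to our cover. Its boundary has three kinds of components.

* The two copies of $\alpha_1\times\mathbb T'$ are the lifts corresponding to $\ell$ and $\ell'$.
* For $i>1$, each copy of $\alpha_i\times\mathbb T'$ factors through $\mathrm{Sym}^2(\alpha_i)\times\prod_{j\ne1,i}\alpha_j$. This has the homotopy type of a $(g-1)$-torus, so the contribution is zero.
* The circle about $w$ meets $C$ twice. It contributes two points for each real $\mathbf x'\in\mathbb T'$ such that the lift of $(w,\mathbf x')$ lies in $\mathcal R$. Their signs agree, because the orientation of $\mathcal R$ reverses across $X_w$.

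Thus $\frac12(z_{HF}\cdot\ell'-z_{HF}\cdot\ell)$ counts these real $\mathbf x'$ modulo $2$.

Push a finger of $\alpha_1$ through $\Pi$, from the $\ell$ side, until it crosses $C$ at a point $y$ next to $w$. The condition on $\mathbf x'$ says that the generator $\mathbf x'\cup y$ represents $\mathfrak s(\ell)$. The flow lines through $y$ and $w$ cancel, leaving the chain $\mathbf x'+p_++p'_+$ of (Q5). The loops in (Q5) are $k$ and $-\tau k$.

The non-real points of $\mathbb T'\cap\tau\mathbb T'$ representing this structure are paired by $\tau$. So the real count is congruent to the full signed count, and (Q5) gives (ii). This argument applies to any real diagram of a rational homology sphere.

## 6. The monopole cycle

### 6.1. Eliminating the connection

Give $M$ an invariant metric that is a flat product near the boundary. Let $M^\infty$ be $M$ with cylindrical ends, with coordinate $t\ge0$. Fix a real connection $A$ for $\mathfrak t$ that is trivial on the ends.

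Given a tuple $\ell$, form $Y_R$ by attaching the solid tori at $t=R$. Give $V_i$ nonnegative scalar curvature, as the mapping torus of a rotation of a nonnegatively curved disc with cylindrical collar. Let $\varpi_i$ be a closed anti-invariant 2-form supported in $V_i\cup\tau V_i$, with integral one on the meridian disc of $V_i$. Extend $A$ to $\mathfrak s(\ell)$ so that $A+b$ is flat on the solid tori when $db=\sum j_i\varpi_i$ there.

Identify $\Lambda$ with the bounded anti-invariant harmonic 1-forms on $M^\infty$ having no limiting $dt$ component [APS]. Let $\pi(b)\in\Lambda$ be the $L^2(M)$ projection of $b|_M$ onto their restrictions. The maps
$$q:L^2_1\to L^1\cap L^2,\qquad(L^2_1+L^\infty)\times L^2_1\to L^2,$$
the second being Clifford multiplication, are bounded uniformly in $R$. Write $\iota_R$ for cutting off at $t=R/2$.

**Lemma 6.** *Let $s\in\Lambda$, and let $\omega\in L^1\cap L^2$ be anti-invariant.*

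(a) *On $M^\infty$, the equations $L(b,f)=(\omega,0)$ and $\pi(b)=s$ have a unique solution in $L^2_1+L^\infty$ with no limiting $dt$ component. Denote its first component by $b(s,\omega)$. Its cross-sectional averages converge to $x(s,\omega)\in\mathbb R^{2n}$, and $|x-s|\le c\|\omega\|$.*

(b) *For large $R$, the equations*
$$L(b,f)=\Big(\omega+\sum m_i*\varpi_i,\ 0\Big),\qquad\pi(b)=s$$
*on $Y_R$ have a unique solution $(b_R,f_R,m_R)$. The solution operator to $(L^2_1+L^\infty)\oplus\mathbb R^n$ is uniformly bounded.*

(c) *If $s_R\to s$ and $\omega_R-\iota_R\omega\to0$, then $b_R\to b(s,\omega)$ locally in $L^2_1$, and $m_{R,i}\to\langle x_i,\gamma_i\rangle$. Beyond $t=t_0$, the form $b_R$ differs from a bounded smooth form with differential $\sum\langle x_i,\gamma_i\rangle\varpi_i$ by an error that tends to zero in $L^2_1+L^\infty$ as $R\to\infty$ and then $t_0\to\infty$.*

*Proof.* Decompose in Fourier modes on the tori. On the nonconstant modes, $L$ is invertible from $L^2_1$ to $L^2$ on the cylinder. On the constant modes it is $\partial_t$, up to an isomorphism, and is inverted by integration. This proves the Fredholm property. It also proves the uniform estimate, up to an $L^2$ term on fixed neighbourhoods of $M$ and the solid tori.

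For a bounded homogeneous solution on $M^\infty$, the function $f$ is harmonic, hence constant, hence zero by anti-invariance. So without the condition on $\pi$, the kernel in (a) is $\Lambda$. The adjoint boundary condition allows a limiting value only for $f$. Thus the cokernel consists of $L^2$ harmonic 1-forms. These vanish because $H^1(M)\to H^1(\partial M)$ is injective [APS]. This proves (a).

If the uniform estimate in (b) failed, we would obtain bounded limiting solutions on $M^\infty$ and the $V_i^\infty$, not all zero, with $\omega=0$ and $s=0$. Their limiting constant modes would match. On $V_i^\infty$, the equation $d^*b=0$ forces the limiting $dt$ component to vanish. By (a), the solution on $M^\infty$ is zero.

Then $f=0$ on $V_i^\infty$, since it is harmonic with zero limit. Stokes' theorem on the meridian disc gives $m_i=0$. Finally $b=0$, since $V_i^\infty$ has no $L^2$ harmonic 1-forms. This is a contradiction. The problem has index zero, so (b) follows. The same limiting argument with nonzero data, and the Fourier decomposition on the necks, give (c). ∎

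### 6.2. Construction

On $\Lambda\times L^2_1(M^\infty)$ consider
$$\mathcal D(s,\Psi)=D_{A+b(s,q(\Psi))}\Psi,\qquad x=x(s,q(\Psi)).$$
These maps are equivariant under $\Gamma$, acting by harmonic gauge transformations. The zeros of $\mathcal D$ are real monopoles, unperturbed on the ends.

The Weitzenböck formula bounds $|\Psi|$ uniformly. Off $M$ it gives $d^*d|\Psi|^2+c_0|\Psi|^4\le0$ with $c_0>0$. Comparison with a multiple of $t^{-2}$ yields
$$|\Psi|^2\le c\,(1+t)^{-2}. \tag{2}$$
The same estimate holds for monopoles on $Y_R$, with $t=R$ on the solid tori. There the barrier is a multiple of $t^{-2}+(2R-t)^{-2}$, extended as a constant over the solid tori.

Since (2) is integrable, Lemma 6 and elliptic estimates show that $\mathcal D^{-1}(0)/\Gamma$ is compact. In particular, $x$ is proper on the zero set and stays within bounded distance of $\Lambda$.

The Dirac operator on $T_i$ twisted by $x_i$ is invertible exactly when $x_i\notin\mathbb Z^2$. Hence $\mathcal D$ is Fredholm of index $n$ over $W$. Modulo compact operators, its derivative is a Dirac operator depending only on $x$.

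The determinant line of this family is orientable over $W$. To see this, note that the complex family extends to operators $D_{x,x'}$ over $W\times W$, with independent limits on the $T_i$ and the $\tau T_i$. The real structure conjugates $D_{x,x'}$ to $D_{x',x}$. Along a loop $x_\lambda$, the real spectral flow is therefore
$$SF_{\mathbb C}(D_{x_\lambda,x_\lambda})=2\,SF_{\mathbb C}(D_{x_\lambda,x_0}).$$
Fix an orientation of this line and one of $\Lambda$.

A *model connection* is a real connection $B$ on $M^\infty$ that equals $A+x$ on the ends, with $x\in W$, and has $D_B$ invertible. One exists for every $x$. Indeed, if $\phi\ne0$ is a real element of the kernel, a small perturbation by a cutoff of $q(\phi)$ inside $M$ decreases the kernel, by unique continuation. The orientation assigns a sign $o(B)$, with
$$o(B)\,o(B')=(-1)^{SF(B,B')} \tag{3}$$
for any real path with limits in $W$. If $x\in\ell$, let $B_R$ be the flat extension of $B$ over the solid tori.

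We will see below that $\Gamma_0$ preserves the orientation. Define $z_{SW}$ by making a small generic $\Gamma_0$-equivariant perturbation of $\mathcal D$ near its zero set over $W$, and pushing forward the resulting oriented $n$-manifold by $x$. Then $z_{SW}\cdot\ell$ is the Euler number, modulo $\Gamma_\ell$, of
$$\mathcal F(s,\Psi)=\big(\mathcal D(s,\Psi),\ (\langle x_i,\gamma_i\rangle-j_i)_i\big).$$

### 6.3. Gluing

By Lemma 6(b), eliminating $(b,f)$ from (1) shows that $SW_R(Y(\ell),\mathfrak s(\ell))$ is the Euler number, modulo $\Gamma_\ell$, of
$$\mathcal F_R(s,\Psi)=\big(D_{A+b_R(s,q(\Psi))}\Psi,\ m_R(s,q(\Psi))-j\big).$$
We compare these maps using three properties.

**Consistency.** The $\mathcal F_R$ are polynomial maps with uniformly bounded coefficients. By Lemma 6(c), $\mathcal F_R(\iota_R\xi)-\iota_R\mathcal F(\xi)\to0$ for each $\xi$. The same holds for directional derivatives and for the action of each element of $\Gamma_\ell$.

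**Convergence of zeros.** For zeros $\xi_R=(s_R,\Psi_R)$, estimate (2) bounds $q(\Psi_R)$ in $L^1\cap L^2$, with uniformly small tails. Hence $m_R(s_R,0)$ is bounded. This is the vector of periods over the $\gamma_i$ of the closed form $b_R(s_R,0)|_M$. So the class of that form, and with it $s_R$, is bounded modulo $\Gamma_\ell$. After applying $\Gamma_\ell$ and passing to a subsequence, elliptic estimates give $\xi_R-\iota_R\xi\to0$ for a zero $\xi$ of $\mathcal F$.

**Stability.** Suppose $x(\xi)\in\ell$, and let $K$ be a compactly supported finite-rank operator with $d\mathcal F_\xi+K$ invertible. Then $d(\mathcal F_R)_{\iota_R\xi}+K$ is uniformly invertible for large $R$.

Otherwise there are unit vectors $(\dot s_R,\phi_R)$ whose images tend to zero. The spinor of $\xi$ is fixed, so Rellich's theorem and the smallness of its tail make $dq(\phi_R)$ subconverge in $L^1\cap L^2$. By Lemma 6(c), the weak limit of $(\dot s_R,\phi_R)$ lies in the kernel of $d\mathcal F_\xi+K$, so is zero. It follows that $\dot s_R\to0$, that $\phi_R\to0$ locally, and that the Dirac operator applied to $\phi_R$ tends to zero.

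For a flat connection on a neck and its solid torus, and a spinor supported there, Weitzenböck gives
$$\|D\phi\|^2\ge\|\nabla\phi\|^2\ge c\|\phi\|_{L^2_1}^2. \tag{4}$$
The second inequality holds because the meridional holonomy on each cross-section is $-1$. By Lemma 6(c), our connection is close to such a flat connection beyond $t=t_0$. A cutoff and (4) give $\phi_R\to0$, a contradiction. The argument also applies when $x(\xi)$ is sufficiently close to $\ell$.

**Comparison of the counts.** Near each zero of $\mathcal F$, choose $K$ as above. The inverse function theorem inverts $\mathcal F+K$ and $\mathcal F_R+K$ on balls of fixed radius. The inverses are uniformly Lipschitz, and they converge by consistency. Finitely many such balls cover the zeros of $\mathcal F$ modulo $\Gamma_\ell$. For large $R$ they also cover the zeros of $\mathcal F_R$.

Add to both maps the same small generic finite sum $\sum\beta_k(s)y_k$, summed over its $\Gamma_\ell$-translates. Here the $\beta_k$ are bump functions and the $y_k$ are compactly supported. The zeros of $\mathcal F$ in these balls become nondegenerate. By stability, each has exactly one nearby zero of the perturbed $\mathcal F_R$. There are no others: along any sequence of zeros in one ball, $K\xi_R$ subconverges, and convergence of the local inverses makes $\xi_R$ converge.

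To compare signs, fix an isomorphism $J:\Lambda\to\mathbb R^n$ and a model connection $B$ with limit in $\ell$. Join the derivative at a zero linearly to $D_B\oplus J$. Since $\ell$ is convex, the stability argument applies along this path.

Cover the path by finitely many intervals, on each of which one finite-rank correction makes the operators invertible. Orientation transport is then a product of signs of finite-dimensional transition determinants. The corresponding determinants on $Y_R$ converge to these. Thus all signs agree when $\mathcal F_R$ is oriented so that $D_{B_R}\oplus J$ has sign $o(B)$.

Applied to a path from $B$ to a gauge translate, the same comparison shows that $\Gamma_0$ preserves the orientation, because $\mathfrak s$ is even. This completes the construction of $z_{SW}$ and proves (i).

### 6.4. Parity

Suppose $Y(\ell)$ is a rational homology sphere. For a real connection $B$ on $Y_R$ with $D_B$ invertible, perturb (1) so that $B$ is the reducible. Let $d(B)$ be the framed count, oriented so that this reducible contributes $+1$. By homotopy invariance,
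$$d(B')=(-1)^{SF(B,B')}d(B). \tag{5}$$

We also have
$$d(B)\equiv1+2\,\mathsf n(B)\pmod4. \tag{6}$$
Indeed, the irreducible framed solutions occur in pairs $\pm\Psi$ of equal sign. Real irreducible configurations modulo gauge form the fixed locus of an involution on the ordinary irreducible configuration space. Perturb equivariantly, first along this locus, then in its normal directions, where the index is also zero, and finally on the free part. The non-real zeros occur in pairs, which proves (6).

For a model connection $B$ with limit in $\ell$, Section 6.3 gives
$$z_{SW}\cdot\ell=\epsilon\,o(B)\,d(B_R). \tag{7}$$
The sign $\epsilon$ comes from eliminating $s$ and depends only on the oriented slopes.

Suppose $\ell,\ell'$ differ in the first coordinate. Let $E_1$ be the line bundle dual to $k$, trivialized outside $V_1$, and put $E_2=\overline{\tau^*E_1}$. Choose a generic connection on $E_1$, trivial outside $V_1$, so that the twisted Dirac operator on $V_1^\infty$ is invertible. Write $B_1,B_2,B_{12}$ for $B_R$ twisted by $E_1$, $E_2$, $E_1E_2$.

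Take a model connection $B'$ with limit in $\ell'$. Join $B_{12}$ to $B'_R$ through real connections whose values on the necks are constant forms in $W$. By (Q6), the spectral flow splits, and the contributions of $V_i$ and $\tau V_i$ are equal. Equations (3), (5) and (7) therefore give
$$z_{SW}\cdot\ell'=\epsilon\,o(B)\,d(B_{12}).$$
The real structure identifies the monopole equations for $B_1$ and $B_2$. So (6) gives
$$\tfrac12(z_{SW}\cdot\ell'-z_{SW}\cdot\ell)\equiv\mathsf n(B_R)-\mathsf n(B_1)-\mathsf n(B_2)+\mathsf n(B_{12})\pmod2. \tag{8}$$

For large $R$ we claim that
$$\eta(D_{B_R})+\eta(D_{B_{12}})=\eta(D_{B_1})+\eta(D_{B_2}). \tag{9}$$
Identify $\mathbb C\oplus E_1E_2$ with $E_1\oplus E_2$ as follows. Use the identity away from $V_1$ and its neck, a quarter turn exchanging the summands on $V_1$, and a slow rotation along the neck. The two connections then differ by $O(1/R)$. By (Q6), all Dirac operators on the linear path between them are invertible. The connections vary only on the neck, where they remain flat. So the local variation formula for $\eta$ [APS] gives zero, proving (9).

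Now apply (Q4) to the right side of (8). The eta terms cancel by (9). The terms $\int a\wedge da$ contribute a universal multiple of the linking number of $k$ and $\tau k$. The result is $\pm\delta\mathcal T(\ell)+c$, with $c$ depending only on the slopes.

This proves (ii), and completes the proofs of Proposition 4 and Theorem A. ∎

## 7. The Pfaffian

### 7.1. Proof of Theorem B

Add tubes to the Seifert surface until its complement is a handlebody. Its preimage is a real Heegaard surface $\Sigma=F\cup_C\tau F$ of even genus $g$. Base all loops along the arc $I=C\setminus w$.

Choose free generators $x_1,\dots,x_g$ of $\pi_1F$ and put $y_a=\tau x_a$. The curves $\alpha_i\subset\Sigma\setminus w$ are words in these generators. Define Fox matrices over $\mathbb Z[H]$ by
$$\mathsf U=(\partial\alpha_i/\partial x_a),\qquad\mathsf V=(\partial\alpha_i/\partial y_a).$$

There are two equivariant intersection forms $\sum_h(u\cdot hu')e^h$ on $H_1(F,I;\mathbb Z[H])$. They are obtained by sliding the endpoints of $u'$ along $I$ to the right, or to the left, of those of $u$. Let $\Theta_\pm$ be their matrices in the basis $x_a$, and put $\Theta=\frac12(\Theta_++\Theta_-)$. Then $\Theta^T=-\overline\Theta$. Define
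$$\Omega=\mathsf U\Theta\mathsf V^T-\mathsf V\Theta^T\mathsf U^T,\qquad P=\mathrm{Pf}\,\Omega. \tag{10}$$

**The coefficients of $P$.** A generic point of $X^\tau\setminus X_w$ consists of points $c_1<\dots<c_{2k}$ of $I$ and pairs $\{y,\tau y\}$. Orient this manifold using the order of the $c_i$ and the negative of the orientation of $F$ for each pair.

These orientations agree across the walls where two real points become a pair. In the sum and product coordinates $(p,q)$ of two points, $dp\wedge dq$ equals $(c_1-c_2)\,dc_1\wedge dc_2$ on one side of the wall. On the other side, for the points $u\pm iv$, it equals $4v\,du\wedge dv$.

The orientation reverses across $X_w$, since an even number of real points is permuted cyclically. So it is the orientation of Section 5.1, and all real spin$^c$ structures are even.

The space $X^\tau$ is connected, and $H_1(\Sigma)^{\tau_*}=(1+\tau_*)H_1(\Sigma)$. Thus the sheets modulo the span of the $\alpha$-curves form an $H$-torsor. By (Q1), this labels the real structures as $\mathfrak s_h$. The underlying spin$^c$ structures differ by $\pm(h-\tau_*h)$, with one fixed sign.

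Lift the curves to the $H$-cover. Each $c\in\alpha_{i(c)}\cap I$ acquires a signed weight $\mu_c\in\pm e^H$. So does each pair with one point on $\alpha_i$ and the other on $\alpha_j$. The label of a generator is given by the product of its weights. In anticommuting variables, the weighted signed count of generators is the coefficient of $\xi_1\cdots\xi_g$ in
$$\exp\Big(\sum_{\text{pairs}}\mu\,\xi_i\xi_j\Big)\prod_{c\text{ increasing}}\big(1+\mu_c\xi_{i(c)}\big).$$
The even part of the ordered product is $\exp\sum_{c<c'}\mu_c\mu_{c'}\xi_{i(c)}\xi_{i(c')}$. This is de Bruijn's identity, and follows because the matrix $(\mathrm{sgn}(j-i))$ has Pfaffian one. Hence the count is the Pfaffian of the matrix whose $(i,j)$ entry is the equivariant intersection number
$$(\alpha_i\times\alpha_j)\cdot\mathrm{Sym}^2(\Sigma\setminus w)^\tau.$$

This entry has two parts. One counts $\alpha_i\cap\tau\alpha_j$ minus $\alpha_j\cap\tau\alpha_i$ in the interior of $F$. The other is the order sum $\sum\mathrm{sgn}(c'-c)\mu_c\mu_{c'}$. By the definition of $\Theta$, the entry $\Omega_{ij}$ has the same two parts, up to universal signs.

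Both expressions are invariant under homotopy of the curves, whereas the order sum alone is not. So the relative signs agree, and the two matrices are equal up to sign. Theorem A now gives $SW_R(Y,\mathfrak s_h)=\pm P_h$.

**The norm of $P$.** The exterior of $C$ is two handlebodies glued along $F$ and $\tau F$. It has a presentation complex with generators $x_a,y_a,\mu$ and relators $\alpha_i(x,y)$ and $\alpha_i(\mu y\mu^{-1},x)$. Therefore
$$\Delta_C(-1)\doteq\det\mathsf M,\qquad\mathsf M=\begin{pmatrix}\mathsf U&\mathsf V\\ \overline{\mathsf V}&-\overline{\mathsf U}\end{pmatrix}.$$
The lifts of the $\alpha$-curves are disjoint. Computing their intersection numbers on the two halves of $\Sigma$ gives
$$\mathsf U\Theta\overline{\mathsf U}^T+\mathsf V\Theta^T\overline{\mathsf V}^T=0.$$
Consequently
$$\mathsf M\begin{pmatrix}0&\Theta\\-\Theta^T&0\end{pmatrix}\mathsf M^T=\begin{pmatrix}\Omega&0\\0&-\overline\Omega\end{pmatrix}.$$
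Taking Pfaffians gives $P\overline P=\pm\det\mathsf M\,\det\Theta$.

It remains to show $\det\Theta\doteq1$. We may take the $x_a$ to be the cores of the bands of $F$. Sliding the ends of the cocores into $I$ gives another free basis, dual to the first under $\Theta_+$. The Fox Jacobian of a change of free basis has determinant $\pm e^h$, so $\det\Theta_+\doteq1$.

Let $\partial$ be the column $(e^{x_a}-1)_a$, and let $\beta$ be the column representing the boundary loop of $F$. Sliding endpoints gives
$$\Theta_+-\Theta_-=\pm\partial\,\overline\partial^{\,T},\qquad\Theta_+\overline\beta=\pm\partial.$$
The boundary loop is trivial in $H$, so $\overline\partial^{\,T}\Theta_+^{-1}\partial=\pm\overline{\partial^T\beta}=0$. The determinant formula for a rank-one change now gives $\det\Theta=\det\Theta_+$. ∎

### 7.2. Proof of Corollary C

Here $\tau_*=-1$ and $|H|$ is odd. The values of $\mathcal T$ lie in $\mathbb Z[1/|H|]$, because the denominators in the torsion at a nontrivial character are factors $\zeta-1$ with $\zeta$ a nontrivial root of unity of order dividing $|H|$.

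Apply Section 5.3 to the present diagram, with $k$ the core dual to any $\alpha$-curve. The two middle terms of $\delta\mathcal T$ coincide, so
$$\tfrac12(P_{h+k}-P_h)\equiv\mathcal T(\mathfrak s_{h+k})-\mathcal T(\mathfrak s_h)+c\pmod2.$$
Summing over an orbit of $k$, which has odd length, gives $c\equiv0$. The cores generate $H$. Hence $P_h\equiv\epsilon(-1)^{\mathcal T(\mathfrak s_h)}\pmod4$ with one sign $\epsilon$.

Both $\mathcal T$ and $\deg$ are invariant under conjugation. Centring the labels at the spin structure therefore gives the stated expression for $P$. That expression equals its conjugate, so $P^2\doteq\Delta_C(-1)$. ∎

For the trefoil, $H=\mathbb Z/3$ and $\mathcal T=\pm\frac19(2,-1,-1)$. Thus $P\doteq1-e^h-e^{-h}$ and $P^2\doteq3-e^h-e^{-h}$. This agrees with $\Delta_C(t)=t-1+t^{-1}+e^h+e^{-h}$.

### 7.3. Links

Let $Y$ be the double cover of $S^3$ branched over an $l$-component link of nonzero determinant. Take a real diagram from a connected Seifert surface with handlebody complement. Join the components of $\partial F$ by $l-1$ orientable bands, which become invariant tubes in $\Sigma$.

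Around each tube add a curve $\alpha$ meeting $\tau\alpha$ in two fixed points $c_\pm$. The two curves bound two bigons from $c_+$ to $c_-$, exchanged by $\tau$. This is a diagram for $Y'=Y\#(l-1)(S^1\times S^2)$, the double branched cover of the Ozsváth–Szabó knotification. Theorem B applies to $Y'$.

There are $2^{l-1}$ real structures on the torsion extension of $\mathfrak s$ to $Y'$. For a generator $\mathbf x$ in $\mathfrak s$, the $2^{l-1}$ generators $\mathbf x\times\mathbf c$ lie in distinct real structures. Indeed, a domain joining two of them has odd total multiplicity on some pair of exchanged bigons, so it is not invariant. Each real structure therefore contains exactly one generator over each $\mathbf x$.

The ordinary grading and $\sigma$ are additive in $\mathbf x$ and $\mathbf c$. The ordinary gradings of $c_+$ and $c_-$ differ by one, and $\sigma(c_\pm)=\pm1$ because the fixed curve does not enter the bigons. These contributions cancel in (Q1). So our bijection of generators preserves the relative real grading.

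By Theorem A, $SW_R(Y,\mathfrak s)=\pm SW_R(Y',\mathfrak s')$ for each of these real structures $\mathfrak s'$. Thus every degree of the link is, up to sign, a coefficient of the Pfaffian (10) of its knotification.
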